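# The Görtz–Haines–Kottwitz–Reuman conjecture and the dimension of basic affine Deligne–Lusztig varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Görtz, Haines, Kottwitz and Reuman comparing an affine Deligne–Lusztig variety $X_w(b)$ in the affine flag variety with the basic one. We also give a non-recursive formula for the dimension of every nonempty basic $X_w(b)$. Both results hold for arbitrary reductive groups, with no regularity or "shrunken" hypothesis on $w$. We deduce a dimension formula for the admissible unions $X(\mu,b)_K$.

## 1. Introduction

Let $G$ be a connected reductive group over a non-archimedean local field $F$. Let $\sigma$ be the Frobenius of $\breve F/F$, let $I$ be a $\sigma$-stable Iwahori subgroup, and let $\widetilde W$ be the Iwahori–Weyl group. Put
$$X_w(b)=\{gI: g^{-1}b\sigma(g)\in IwI\},\qquad \dim\emptyset=-\infty .$$
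Write $\nu_b$ for the Newton point of $b\in B(G)$, $\kappa$ for the Kottwitz map, and $b_0$ for the basic class with $\kappa(b_0)=\kappa(b)$.

**Conjecture** ([GHKR10, Conj. 9.5.1(b)], extending [GHKR06, Conj. 7.5.1]). *For fixed $b$ and $\ell(w)\gg0$, the variety $X_w(b)$ is nonempty if and only if $X_w(b_0)$ is, and then*
$$\dim X_w(b)=\dim X_w(b_0)-\tfrac12\big(\langle2\rho,\nu_b\rangle+\operatorname{def}(b)-\operatorname{def}(b_0)\big).\tag{1.1}$$

Here $G_{\rm ad}$ must be taken simple, since otherwise $w$ could be long in one factor only.

### Previous results

For basic $b$, nonemptiness was determined by Görtz, He and Nie [GHN]. The dimension was determined by He [He14] for $w$ in the shrunken Weyl chambers. For general $w$, He notes in [He21, §1.3] that not even a conjectural formula had been formulated.

He [He21] proved the conjecture for shrunken $w$. Related results are due to Milićević–Schwer–Thomas [MST] for translations $b$ and to Schremmer [Sch] for sufficiently regular $w$. Beyond the shrunken chambers there are results in small rank, such as [Ya], and for special families of elements [MV, HNY, NSY].

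For the unions $X(\mu,b)_K$, dimension formulas were known for quasi-split groups under regularity assumptions on $\mu$ [HY, Sa21, Sa24]. For general groups, Sadhukhan [Sa22] treated the maximal $b$ when $\mu$ has depth at least two.

### New results

Let $V$ be the reduced apartment, with origin at a special vertex of the base alcove $\mathfrak a$. Let $\Phi$ be the reduced root system for which the walls are $\{\gamma=k\}$, with $\gamma\in\Phi$ and $k\in\mathbb Z$. Let $W$ be its Weyl group. We project coweights to $V$. For dominant $\lambda$, let $\lambda^\diamond$ be its average under the diagram automorphism induced by $\sigma$.

Let $r(b)$ be the $F$-rank of $\mathbf J_b/Z(G)$, where $\mathbf J_b$ is the $\sigma$-centralizer. Thus $\operatorname{def}(b)-\operatorname{def}(b_0)=r(b_0)-r(b)$.

**Theorem A.** *There is a constant $c$, depending only on $\Phi$, with the following property. Let $w\in Wt^\lambda W$ with $\lambda$ dominant, and suppose $\nu_b+c\rho^\vee\le\lambda^\diamond$. Then $X_w(b)\ne\emptyset$ if and only if $X_w(b_0)\neq\emptyset$, and (1.1) holds.*

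*In particular, the conjecture holds whenever $G_{\rm ad}$ is $F$-simple, with a length threshold linear in $\langle2\rho,\nu_b\rangle$.*

The *root sequence* of a gallery $C_0,\dots,C_n$ in $V$ is $(\gamma_1,\dots,\gamma_n)$, where $\gamma_j\in\Phi$ is constant on the $j$-th wall and increases from $C_{j-1}$ to $C_j$.

For $A\in\operatorname{Aut}(\Phi)$, call a sequence of roots $(\eta_1,\dots,\eta_f)$ *$A$-balanced* if there are $\zeta_0,\dots,\zeta_f\in V$ with
$$\zeta_i=s_{\eta_i}\zeta_{i-1},\qquad \eta_i(\zeta_i)>0,\qquad \zeta_f=A\zeta_0 .$$
We call $\zeta_0$ a *witness*. The empty sequence is balanced. The *value* of the sequence is
$$f-\dim V^{s_{\eta_1}\cdots s_{\eta_f}A}.$$

The set $B(G)_w=\{b:X_w(b)\neq\emptyset\}$ has a least element $b_{\min}(w)$. This is due to Viehmann [Vi21] and is recovered in §3.

**Theorem B.** *Let $w\in\widetilde W$ be arbitrary, and let $A$ be the linear part of $w\sigma$. Choose any minimal gallery from $\mathfrak a$ to $w\mathfrak a$. Let $e$ be the largest value of an $A$-balanced subsequence of its root sequence. Then, for every $b$,*
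$$\dim X_w(b)\le\tfrac12\big(\ell(w)+e+r(b)\big)-\langle\rho,\nu_b\rangle .$$
*Equality holds for $b=b_{\min}(w)$. If it holds for $b$, it holds for every $b'\in B(G)$ with $b_{\min}(w)\le b'\le b$.*

*In particular, if $b$ is basic and $X_w(b)\neq\emptyset$, then*
$$\dim X_w(b)=\tfrac12\big(\ell(w)+e+r(b)\big).$$

For example, take $G=\mathrm{SL}_2$ and $w$ of odd length $n$. The root sequence is constant and $A=-1$. The balanced subsequences have at most one term and value $0$, so $\dim X_w(1)=(n+1)/2$.

**Corollary C.** *There is a constant $c'$, depending only on $\Phi$, such that for every $\sigma$-stable parahoric $K\supset I$, every $\mu$, and every $b\in B(G,\mu)$ with $\nu_b+c'\rho^\vee\le\mu^\diamond$,*
$$\dim X(\mu,b)_K=\dim X(\mu,b_0)_K-\tfrac12\big(\langle2\rho,\nu_b\rangle+\operatorname{def}(b)-\operatorname{def}(b_0)\big).$$

The term $\dim X(\mu,b_0)_K$ is given, for all $G,\mu,K$, by Theorem B, the criterion of [GHN], and (6.1) below. These formulas are finite maxima, and our proof does not make $c$ or $c'$ explicit.

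### Method

Define
$$e_b(w)=2\dim X_w(b)-\ell(w)+\langle2\rho,\nu_b\rangle-r(b),\qquad e(w)=\max_b e_b(w).$$
Let $\operatorname{Top}(w)$ be the set of classes attaining the maximum. Equation (1.1) says that $e_b(w)=e_{b_0}(w)$. The proof has three parts.

1. In §3 we bend the axis of $b\sigma$ in the building. This shows that no component of a non-minimal Newton stratum is closed in $IwI$, and hence that $\operatorname{Top}(w)$ is closed downwards as far as $b_{\min}(w)$.
2. In §4 a fixed-point argument identifies $e(w)$ with the number $e$ in Theorem B.
3. In §5 we use this formula to find a top class whose Newton point is within bounded distance of $\lambda^\diamond$.

The use of folded galleries goes back to [GHKR06, GHKR10]. The way we combine purity with dimension bounds follows [Vi20, MV].

## 2. Preliminaries

From now on, $w$ denotes the element $w\sigma$ of $\mathcal W=\widetilde W\sigma$. It acts on $V$ as an affine isometry for a fixed $\operatorname{Aut}(\Phi)$-invariant inner product.

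For $y\in\mathcal W$, let $\bar y$ be its linear part, $\dot y\in G(\breve F)\sigma$ a lift, and $[y]\in B(G)$ its class. Put $v_y=\lim y^k(0)/k$. The dominant conjugate $v_y^+$ is $\nu_{[y]}$, and there is a point $o\in V$ with $y(o)=o+v_y$. The element $y$ is *straight* if $\ell(y)=\langle2\rho,\nu_{[y]}\rangle$, or equivalently $\ell(y^k)=k\ell(y)$ for all $k\ge1$.

Let $\Psi\subset\Phi$ be $\bar y$-stable with $\Psi\cap-\Psi=\emptyset$. Any gallery from an alcove $C$ to $yC$ satisfies
$$\#\{j:\gamma_j\in\Psi\}-\#\{j:\gamma_j\in-\Psi\}=\sum_{\gamma\in\Psi}\gamma(v_y).\tag{2.1}$$
To see this, concatenate $k$ successive $y$-translates of the gallery, divide by $k$, and let $k\to\infty$.

For $\zeta\in V$, a *$\zeta$-region* is a component of the complement of the walls parallel to $\zeta$.

**Lemma 2.1.** *If $\bar y\zeta=\zeta$ and $y$ stabilizes a $\zeta$-region, then $r([y])=\dim V^{\bar y}$.*

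*Proof.* We may assume that $G$ is adjoint and that $\zeta$ is general in $V^{\bar y}$. The group $\mathbf J_{[y]}$ is the form of the centralizer of $v_y$ with Frobenius $\operatorname{Ad}\dot y$. It contains a split torus with real cocharacter space $V^{\bar y}$.

Let $L$ be the centralizer of this torus. Its alcoves are the $\zeta$-regions. Frobenius stabilizes one of them and has a unique fixed point in the reduced apartment of $L$. Hence $L$ has semisimple $F$-rank zero, and the torus is maximal split. ∎

By (2.1), the lemma applies to straight $y$ with $\zeta=v_y$. We use the following known results.

**(F1)** Every class in $B(G)$ is $[x]$ for a straight $x$ [He14, Thm. 3.7].

**(F2)** Let $s$ be a simple affine reflection. If $\ell(sws)=\ell(w)$, then $\dim X_w(b)=\dim X_{sws}(b)$. If $\ell(sws)=\ell(w)-2$, then
$$\dim X_w(b)=1+\max\{\dim X_{sw}(b),\dim X_{sws}(b)\}.$$
These steps reduce every element to elements of minimal length in their conjugacy classes. For such $w$, only $b=[w]$ occurs, with dimension $\ell(w)-\langle2\rho,\nu_b\rangle$. See [HN], [He14], and the summary in [He21, §3].

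By (F1), (F2) and Lemma 2.1, all our numerical assertions depend only on the action of $w$ on the wall arrangement. **We may therefore assume that $F=\mathbb F_q((t))$ and that $G$ is adjoint and defined over $\mathbb F_q$.** This standard reduction (compare [GHN, §2]) changes $\lambda$ by a bounded amount.

**(F3)** Normalize the Hecke algebra by $T_s^2=XT_s+1$. The class polynomials $f_{w,\mathcal O}\in\mathbb N[X]$ are the coordinates of $T_w$ in the basis of the twisted cocenter given by minimal length elements [HN]. By [He14, Thm. 6.1],
$$e_b(w)=\max_{\mathcal O\mapsto b}\big(\deg f_{w,\mathcal O}+\ell(\mathcal O)\big)-\langle2\rho,\nu_b\rangle-r(b).$$

**(F4)** Let $Y$ be the quotient of $I\dot wI$ by a sufficiently deep congruence subgroup. The class in $B(G)$ is well defined on $Y$, and the sets $Y_{\le b}$ are closed. The Newton stratum $Y_b$ satisfies
$$\operatorname{codim}Y_b=\ell(w)-\langle2\rho,\nu_b\rangle-\dim X_w(b).$$
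See [He16, Thm. 2.23] and [MV, §3.1].

**(F5)** The function $h(b)=\langle\rho,\nu_b\rangle+\frac12r(b)$ increases by one along each covering relation of $B(G)$. This is Chai's length formula in the form of [Vi20, Thm. 3.4].

**(F6)** (Strong purity.) Suppose that a family over an irreducible variety $S$ has generic class $b$, and that $b$ covers $b'$. Then $S_{\le b'}$ is empty or of pure codimension one. See [Ha, Prop. 1] and [MV, §3.2].

For an affine root $a$, let $U_a$ be the one-parameter root group fixing the half-space $a\ge0$. For an alcove $\mathfrak c\subset V$, let $I_{\mathfrak c}$ be its Iwahori subgroup and $\operatorname{ret}_{\mathfrak c}$ the retraction of the building onto $V$ centred at $\mathfrak c$.

## 3. Closed components of Newton strata

An element $\phi\in G(\breve F)\sigma$ acts isometrically on the building. It is conjugate to some $\dot x$, so $\nu_\phi$ is the limit of $1/k$ times the dominant vector distance from $p$ to $\phi^kp$, for any point $p$. In particular,
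$$d(p,\phi^kp)\ge k|\nu_\phi|.$$
If $\nu_\phi\neq0$, then $\phi$ has an *axis*: a line $\Lambda$ in an apartment, of speed $|\nu_\phi|$, with $\phi\Lambda(t)=\Lambda(t+1)$. We also use that $\nu<\nu'$ implies $|\nu|<|\nu'|$ for dominant vectors.

**Theorem 3.1.** *Suppose that an irreducible component $Z$ of $Y_b$ is closed in $Y$. Then $b$ is the least element of $B(G)_w$. Moreover, there is $v\in W\nu_b$ such that*
$$\bar wv=v,\qquad\langle w(0),v\rangle=|v|^2,\qquad\gamma_j(v)\ge0\ \text{ for all }j,\tag{3.1}$$
*where $(\gamma_j)$ is the root sequence of a minimal gallery from $\mathfrak a$ to $w\mathfrak a$.*

The first and last conditions say that $w\mathfrak a$ is a $P$-alcove in the sense of [GHKR10].

*Proof.* We may assume $\nu_b\ne0$. Let $Z^\circ\subset Z$ be the open set of points lying on no other component of $Y_b$. It is stable under conjugation by the connected group $I$. Every irreducible subset of $\overline{Y_b}$ meeting $Z^\circ$ lies in $\overline Z=Z$. Take $\phi\in Z^\circ$ and an axis $\Lambda$ of $\phi$.

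**Step 1: bending the axis.** Let $o=\Lambda(t_0)$, and let $H$ be its stabilizer in $I$. This group is connected. For $g\in H$, the element $g\phi$ maps $\Lambda(t_0-1)$ to $o$, so $|\nu_{g\phi}|\le|\nu_b|$.

The generic class of $H\phi$ is at least $b$, and hence equals $b$. Thus $H\phi\subset Z$, and *every* $g\phi$ has class $b$. Since $(g\phi)^2\Lambda(t_0-1)=g\Lambda(t_0+1)$, we obtain
$$d\big(\Lambda(t_0-1),g\Lambda(t_0+1)\big)\ge2|\nu_b|.$$
So the path that follows $\Lambda$ up to $o$ and $g\Lambda$ afterwards is geodesic at $o$.

**Step 2: $\mathfrak a$ and $\Lambda$ lie in one apartment.** On short segments of $\Lambda$ before and after $o$, the map $\operatorname{ret}_{\mathfrak a}$ agrees with elements $i_-,i_+\in I$. Then $i_-^{-1}i_+\in H$. By Step 1, $\operatorname{ret}_{\mathfrak a}\circ\Lambda$ has no corner at $t_0$. As $t_0$ was arbitrary, it is a straight line.

The retraction preserves distances from points of $\mathfrak a$, so it is an isometry on $\mathfrak a\cup\Lambda$. A subset of the building that has nonempty interior and is isometric to a subset of $V$ lies in an apartment [AB, Thm. 11.53, applied to each factor]. Since $\breve F$ is complete, this apartment is an $I$-translate of $V$.

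After conjugating by $I$, we may assume that $\Lambda\subset V$, with velocity $v\in W\nu_b$. The union of the lines parallel to $\Lambda$ is the building of the centralizer $M$ of $v$, and it is $\phi$-stable. After conjugating further by $I\cap M$, we may assume that $D=\phi^{-1}\mathfrak a$ lies in $V$. The axis may now leave $V$, but it remains parallel to $v$.

Now $D=w^{-1}\mathfrak a$, and $\phi$ agrees with $w$ on $D$. Since $\phi$ permutes the oriented lines parallel to $\Lambda$, we get $\bar wv=v$.

**Step 3: no wall is crossed backwards.** Let $a$ be an affine root that is positive on $\mathfrak a$ and whose gradient is negative on $v$. We show that $a$ is positive on $D$.

Write $U_a=\{u(x)\}$ and $\psi=\operatorname{Ad}\phi$. The group $U_a$ lies in the unipotent radical $N$ of the stabilizer of $\Lambda(-\infty)$. It fixes balls about $\Lambda(-k)$ whose radii tend to infinity. Hence $\psi^k(U_a)\to1$, and
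$$n=u(x)\,\psi(u(x))\,\psi^2(u(x))\cdots$$
converges in $N$. We have $u(x)\phi=n\phi n^{-1}$. Thus $U_a\phi\subset Y_b$, and $u(x)\phi\in Z^\circ$ for general $x$. For such $x$, Step 2 shows that $n^{-1}\mathfrak a$ and $\Lambda$ lie in an apartment.

Let $p\in\mathfrak a$. Both $p$ and $n^{-1}p$ lie on lines parallel to $\Lambda$. The element $n^{-1}$ maps the ray from $p$ to $\Lambda(-\infty)$ onto the corresponding ray from $n^{-1}p$, and it fixes a tail of that ray pointwise. The two parallel lines therefore coincide, and $n^{-1}p=p$.

So $n$ fixes $\mathfrak a$. So does $\psi(n)=u(x)^{-1}n$, which means that $n$ fixes $D$. For some $k$ independent of $x$, this gives
$$u(x)^{-1}D=\psi(u(x))\cdots\psi^k(u(x))\,D .$$
Both sides are morphisms from $\mathbb A^1$ to the affine flag variety. They agree for general $x$, hence everywhere. The right side factors through $x\mapsto x^q$ and has zero differential. If $a$ were negative on $D$, the left side would be an immersion. So $a$ is positive on $D$.

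Applying $w$ to a minimal gallery from $D$ to $\mathfrak a$ now gives $\gamma_j(v)\ge0$ for all $j$.

**Step 4: minimality.** Concatenate $k$ successive $w$-translates of a minimal gallery from $\mathfrak a$ to $w\mathfrak a$. All roots of the resulting gallery are nonnegative on $v$.

For any $\phi'\in I\dot wI$, there is a gallery of the same type from $\mathfrak a$ to $\phi'^k\mathfrak a$. Its retraction is a folding of the concatenation, and a fold can occur only on an attempt to recross a wall. By induction along the gallery, every fold is in a wall parallel to $v$.

Let $\operatorname{pr}$ be the average over the stabilizer of $v$ in $W$. It follows that
$$\operatorname{pr}\big(\operatorname{ret}_{\mathfrak a}(\phi'^k0)\big)=\operatorname{pr}(w^k0).$$
The point $\phi^k0$ stays within bounded distance of $kv$. Taking $\phi'=\phi$ therefore gives $\operatorname{pr}(w^k0)/k\to v$, and in particular $\langle w(0),v\rangle=|v|^2$. For arbitrary $\phi'$, we conclude that $v$ lies in the convex hull of $W\nu_{\phi'}$. Thus $\nu_b\le\nu_{\phi'}$. ∎

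The stratum of a minimal element of $B(G)_w$ is closed. So the theorem shows in particular that $b_{\min}(w)$ exists.

**Corollary 3.2.** *If $b\in\operatorname{Top}(w)$ and $b_{\min}(w)\le b'\le b$, then $b'\in\operatorname{Top}(w)$.*

*Proof.* For an irreducible closed $S\subset Y$ with generic class $b_S$, put $\epsilon(S)=-\operatorname{codim}S-h(b_S)$. By (F4), the maximum of $\epsilon(S)$ subject to $b_S=b$ is $(e_b(w)-\ell(w))/2$. Call $S$ *extremal* if it maximizes $\epsilon$ among all irreducible closed subsets. The generic classes of the extremal sets are exactly the top classes.

Let $S$ be extremal. Suppose that $b_S$ covers $b_1$ and that $p\in S_{\le b_1}$. By (F6), $p$ lies on a component $S_1$ of $S_{\le b_1}$ of codimension one. By (F5), $\epsilon(S_1)\ge\epsilon(S)$, with equality only if $b_{S_1}=b_1$. Hence $S_1$ is extremal with generic class $b_1$.

If $b_S\ne b_{\min}(w)$, Theorem 3.1 provides a point of $S$ of smaller class. By induction, every extremal set contains a point $p$ of class $b_{\min}(w)$. Now take $S$ extremal with $b_S=b$, and apply the preceding paragraph to such a $p$ along a maximal chain from $b$ down to $b'$. ∎

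## 4. The formula for $e(w)$

### 4.1 A fixed-point lemma

Fix a sequence of roots $(\gamma_1,\dots,\gamma_n)$ and $A\in\operatorname{Aut}(\Phi)$. For $J\subset\{1,\dots,n\}$, put
$$\bar u_j=\prod_{i\in J,\ i\le j}s_{\gamma_i}\quad(\text{in increasing order}),\qquad\beta_j=\bar u_j\gamma_j,\qquad B=\bar u_nA.$$
The subsequence indexed by $J$ is balanced with witness $\zeta$ exactly when $B\zeta=\zeta$ and $\beta_j(\zeta)>0$ for all $j\in J$. Call it *regular* if a witness can be chosen with $\beta_j(\zeta)\ne0$ for all $j$.

Put $\operatorname{val}(J)=|J|-\dim V^B$, whether or not $J$ is balanced. Adding an index multiplies $B$ by a reflection, so
$$J\subset J'\ \Longrightarrow\ \operatorname{val}(J)\le\operatorname{val}(J').\tag{4.1}$$

For $\gamma\in\Phi$, define $\pi_\gamma(z)=z$ if $\gamma(z)\ge0$, and $\pi_\gamma(z)=s_\gamma z$ otherwise. A vector is *regular* if no root vanishes on it. Put
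$$\operatorname{St}(\zeta)=\{z:\gamma(z)>0\text{ for every root }\gamma\text{ with }\gamma(\zeta)>0\}.$$

**Lemma 4.1.** *Let $E$ be a set of indices disjoint from $J$. Put $g_j=\pi_{\beta_j}$ for $j\in E$ and $g_j=\mathrm{id}$ otherwise. Let $Q_0,\dots,Q_n$ be nonempty open convex cones such that:*

- *$g_j\cdots g_1$ maps the regular vectors of $Q_0$ into $Q_j$;*
- *$Q_n=BQ_0$;*
- *$\beta_j>0$ on $Q_j$ for $j\in J$.*

*Then there is $\zeta\in Q_0$ such that the vectors $z_j=g_j\cdots g_1\zeta$ satisfy $z_j\in Q_j$, $z_n=B\zeta$, and $\beta_j(z_j)>0$ for $j\in J\cup E$. The set*
$$J'=J\cup\{j:z_j\neq z_{j-1}\}$$
*is balanced with witness $\zeta$, and its roots $\beta'_j$ satisfy $\beta'_j(\zeta)=\beta_j(z_j)$.*

*Proof.* The map $\Pi=B^{-1}g_n\cdots g_1$ sends regular vectors of $Q_0$ to regular vectors of $Q_0$. Its forward orbits are finite, so it has a periodic orbit $O$ consisting of such vectors.

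Each $\pi_\gamma$ is distance non-increasing, and it strictly decreases the distance between points on opposite sides of $\ker\gamma$. But $\Pi$ preserves the sum of the pairwise distances in $O$. Hence, for $j\in E$, the set $g_{j-1}\cdots g_1O$ lies strictly on one side of $\ker\beta_j$.

All the maps are therefore linear on the successive convex hulls, and the barycentre $\zeta$ of $O$ has the stated properties. The vectors $\bar u_j^{-1}z_j$ exhibit $J'$ as balanced and give the last identity. ∎

**Corollary 4.2.** *Every balanced set is contained in a regular balanced set.*

*Proof.* Given a witness $\zeta$, take $E=\{j:\beta_j(\zeta)=0\}$ and $Q_j=\operatorname{St}(\zeta)$ for all $j$. ∎

Now let $(\gamma_j)$ come from a minimal gallery $\mathfrak a=\mathfrak a_0,\dots,\mathfrak a_n=w\mathfrak a$, and take $A=\bar w$. Define $u_j$ like $\bar u_j$, using the affine reflections in the walls crossed. Put
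$$\Gamma_j=u_j\mathfrak a_j,\qquad y_J=u_nw.$$
This *folded gallery* runs from $\mathfrak a$ to $y_J\mathfrak a$ and stutters exactly at the indices in $J$. The root $\beta_j$ is normal to its $j$-th panel and points into $\Gamma_j$.

We identify the alcoves of the building with the points of the neutral component of the affine flag variety. In the next two proofs, galleries in the building have the same type as $(\mathfrak a_j)$.

### 4.2 Upper bound

For alcoves $\mathfrak c,D\subset V$, let $Q(\mathfrak c,D)$ be the open cone on which all roots of a minimal gallery from $\mathfrak c$ to $D$ are positive. It contains $D-\mathfrak c$, so it is nonempty.

**Lemma 4.3.** *Let $D\to D'$ be a step away from $\mathfrak c$, with root $\alpha$. Then $\pi_\alpha$ maps the regular vectors of $Q(\mathfrak c,D)$ into $Q(\mathfrak c,D')$.*

*Proof.* We have $Q(\mathfrak c,D')=Q(\mathfrak c,D)\cap\{\alpha>0\}$. Take $z\in Q(\mathfrak c,D)$ with $\alpha(z)<0$. Let $a'$ be an affine root that is negative on $\mathfrak c$ and positive on $D$, with gradient $\gamma$. We must show that
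$$\gamma(s_\alpha z)=\gamma(z)-\gamma(\alpha^\vee)\alpha(z)>0.$$
This is clear if $\gamma(\alpha^\vee)\ge0$.

Otherwise, let $a$ be the affine root with gradient $\alpha$ that vanishes between $D$ and $D'$. Then $a'\circ s_a=a'-\gamma(\alpha^\vee)a$ is negative on $\mathfrak c$. It is positive on $D$, because $a'$ is positive on $D'$. Hence its gradient $\gamma\circ s_\alpha$ is positive on $z$. ∎

**Proposition 4.4.** *For every $b\in B(G)_w$, there is a balanced set of value at least $e_b(w)$.*

*Proof.* Represent $b$ by $\phi=\dot x$ with $x$ straight. Choose a bounded subvariety $S\subset X_w(b)$ of full dimension. After conjugating $x$ by an element of length zero, we may assume that $S$ lies in the neutral component. Its points are then galleries $C_0,\dots,C_n=\phi C_0$.

All retractions onto $V$ send these galleries into one finite set $\Sigma$ of alcoves. The alcoves $x^{-k}\mathfrak a$ lie on an infinite minimal gallery, which crosses each wall at most once. So for $\mathfrak c=x^{-k}\mathfrak a$ with $k\gg0$, the alcove $x\mathfrak c$ lies on a minimal gallery from $\mathfrak c$ to each $D\in\Sigma$. This gives $I_{x\mathfrak c}D\subset I_{\mathfrak c}D$, and, after increasing $k$, also $Q(\mathfrak c,D)=Q(x\mathfrak c,D)$.

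In particular, $\operatorname{ret}_{\mathfrak c}$ and $\operatorname{ret}_{x\mathfrak c}$ agree on our galleries. Since $\operatorname{ret}_{x\mathfrak c}\circ\phi=x\circ\operatorname{ret}_{\mathfrak c}$, each retracted gallery $\Gamma$ satisfies
$$\Gamma_n=x\Gamma_0,\qquad Q(\mathfrak c,\Gamma_n)=\bar x\,Q(\mathfrak c,\Gamma_0).$$
Choose a $\Gamma$ that occurs on a subset of $S$ of full dimension. Suppose it has $f$ folds, $p$ steps away from $\mathfrak c$, and $m$ steps towards $\mathfrak c$. Comparing distances from $\mathfrak c$ gives $p-m=\ell(x)=\langle2\rho,\nu_b\rangle$.

Let $\mathcal G$ be the variety of all galleries retracting to $\Gamma$. Given $C_j$, the choices for $C_{j-1}$ form $\mathbb G_m$ at a fold, a point at a step away from $\mathfrak c$, and $\mathbb A^1$ at a step towards $\mathfrak c$. Thus the endpoint map $\mathcal G\to I_{\mathfrak c}\Gamma_n$ is smooth of relative dimension $f+m$. Since $\phi$ has zero differential, the subscheme $\{C_n=\phi C_0\}$ has tangent spaces of dimension at most $f+m$. Using $n=f+p+m$ and Lemma 2.1, we get
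$$e_b(w)\le f-\dim V^{\bar x}.$$

Apply an element of the affine Weyl group to the whole configuration so that $\Gamma_0=\mathfrak a$. Then $\Gamma$ is the folded gallery of a set $J$, and $x$ becomes $y_J$. So $e_b(w)\le\operatorname{val}(J)$.

Let $E$ be the set of steps away from $\mathfrak c$, and put $Q_j=Q(\mathfrak c,\Gamma_j)$. At a step towards $\mathfrak c$ we have $Q_{j-1}\subset Q_j$. At a fold the wall separates $\mathfrak c$ from $\Gamma_j$, so $\beta_j>0$ on $Q_j$. Together with Lemma 4.3, this verifies the hypotheses of Lemma 4.1. We conclude by (4.1). ∎

### 4.3 Lower bound

**Proposition 4.5.** *If $J$ is regular and balanced, then $e_{[y_J]}(w)\ge\operatorname{val}(J)$.*

*Proof.* Write $y=y_J$, $v=v_y$, $\phi=\dot y$ and $f=|J|$. Choose an integral witness $\zeta$ with all $\beta_j(\zeta)\neq0$. The folded gallery $\Gamma$ stays in one $\zeta$-region, which is therefore $y$-stable. Thus $r([y])=\dim V^{\bar y}$, and every root vanishing on $\zeta$ vanishes on $v$.

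Let $p$ and $m$ count the indices $j\notin J$ with $\beta_j(\zeta)>0$ and $\beta_j(\zeta)<0$ respectively. By (2.1),
$$p-m=\langle2\rho,v^+\rangle-2\chi,\qquad\text{where }\chi=\sum_{\gamma(\zeta)<0<\gamma(v)}\gamma(v).\tag{4.2}$$

Let $N$ be the unipotent radical of the stabilizer of the end in direction $-\zeta$. Choose $o\in V$ with $y(o)=o+v$, and a large integer $R$. For $z\in V$, let $\mathcal R(z)$ be the set of affine roots $a$ whose gradient $\gamma$ satisfies
$$\gamma(\zeta)<0,\qquad a(z)\ge-R\,\gamma(\zeta)^2.$$
Let $N_0\subset N_1\subset N$ be the completed products of the $U_a$ over $\mathcal R(o)$ and over $\mathcal R(o)\cup\mathcal R(o+v)$. For large $R$ they are groups, by the commutator relations and the strict superadditivity of the square. We have $\phi N_0\phi^{-1}\subset N_1$.

The argument for (2.1) shows that $\mathcal R(o+v)\setminus\mathcal R(o)$ has $\chi$ elements. For large $R$ they are all negative on $\Gamma_n$. Hence $N_1\Gamma_n$ is an affine space of dimension $\dim N_0\Gamma_n+\chi$.

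Let $\mathcal G$ be the variety of galleries with $C_j\in N_0\Gamma_j$ for all $j$. For large $R$, the group $N_0$ contains the root groups of $N$ belonging to the panels of $\Gamma$. Building galleries backwards as before shows that $\mathcal G$ is nonempty of pure dimension $\dim N_0\Gamma_n+f+m$. Both $C_n$ and $\phi C_0$ lie in $N_1\Gamma_n$. By Krull's theorem, the locus $\{C_n=\phi C_0\}$ is empty or has dimension at least $f+m-\chi$.

To see that it is nonempty for large $R$, take any gallery in $\mathcal G$. Then $C_n=u\phi C_0$ for some $u\in N$. We can write $u\phi=g\phi g^{-1}$ with $g\in N$. Indeed, $N$ has a $\phi$-stable central filtration whose quotients are isocrystals, and $1-\phi$ is surjective on every isocrystal over $\breve F$. After enlarging $R$, the gallery $(g^{-1}C_j)$ lies in our locus.

A minimal gallery of given type is determined by its ends. So $\dim X_w([y])\ge f+m-\chi$, and (4.2) gives the result. ∎

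Propositions 4.4 and 4.5, Corollary 4.2 and (4.1) together give the following.

**Theorem 4.6.** *For any minimal gallery from $\mathfrak a$ to $w\mathfrak a$, the number $e(w)$ is the largest value of a $\bar w$-balanced subsequence. The maximum is attained at a set $J$ with $[y_J]\in\operatorname{Top}(w)$.* ∎

Combined with Corollary 3.2, this proves **Theorem B**.

All $\gamma_j$ are positive on some common vector $z$. Along a balanced subsequence the numbers $\langle\zeta_i,z\rangle$ strictly increase, so $f<|W|$. Hence $e(w)$ is an integer with
$$-\dim V\le e(w)\le|W|.\tag{4.3}$$

## 5. A large top class

Define
$$\operatorname{gap}(w)=\ell(w)-\max_{b\in\operatorname{Top}(w)}\langle2\rho,\nu_b\rangle.$$

**Theorem 5.1.** *The function $\operatorname{gap}$ is bounded above on $\mathcal W$.*

For an alcove $C=z\mathfrak a$, with $z$ in the affine Weyl group, put $w^C=z^{-1}wz$. Theorem 4.6 computes $e(w^C)$ from $\bar w$ and any minimal gallery from $C$ to $wC$.

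**Lemma 5.2.** *Let $C'$ lie on a minimal gallery from $C$ to $wC$, at gallery distance $d$ from $C$. Then there is $z\in\mathcal W$ with $\operatorname{gap}(z)\ge\operatorname{gap}(w^C)-2d$ such that either $e(z)<e(w^C)$, or $z=w^{C'}$ and $e(z)=e(w^C)$.*

*Proof.* Write $w^C=w_1w_2$ with lengths adding, $\ell(w_1)=d$, and $w^{C'}=w_2w_1$. Expand $T_{w_2}T_{w_1}=\sum c_zT_z$ with $c_z\in\mathbb N[X]$. Every $z$ that occurs has $\ell(z)\ge\ell(w^C)-2d$. Only $z=w_2w_1$ has $c_z(0)\neq0$.

By (F3), $e_b(w^C)=\max_z(\deg c_z+e_b(z))$ for all $b$. Choose $z$ with $\deg c_z+e(z)=e(w^C)$. Then $\operatorname{Top}(z)\subset\operatorname{Top}(w^C)$, and the claims follow. ∎

**Lemma 5.3.** *Let $z,\mu\in V$ and $t>0$. Some composite of maps $\pi_\theta$ with $\theta(\mu)>0$ sends the regular vectors of $\operatorname{St}(z)$ into $\operatorname{St}(z+t\mu)$.*

*Proof.* The cone $Q(s)=\operatorname{St}(z+s\mu)$ changes at finitely many $s$. At such an $s$ we have $Q(s-\varepsilon)\subset Q(s)$. The cone $Q(s+\varepsilon)$ is cut out of $Q(s)$ by the inequalities $\theta>0$ for the roots with $\theta(z+s\mu)=0<\theta(\mu)$.

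These $\pi_\theta$ preserve $Q(s)$, and they strictly increase $\langle\cdot,\mu\rangle$ whenever they move a vector. Cycling through them $|W|$ times therefore achieves all the inequalities. ∎

*Proof of Theorem 5.1.* Call a sequence $(w_k)$ *bad* if $\operatorname{gap}(w_k)\to\infty$, and suppose one exists. By (4.3), we may pass to a subsequence that is *tame*, meaning:

- $e=e(w_k)$ and $A=\bar w_k$ are constant;
- for each root $\gamma$, the sequence $\gamma(w_k0)$ is constant or tends to $\pm\infty$.

Let $\Phi_0$ be the set of roots for which this sequence is constant, and $\Phi_1\ne\emptyset$ the set for which it tends to $+\infty$. There is $\mu$ in the coroot lattice that vanishes on $\Phi_0$ and is positive on $\Phi_1$: take a multiple of $w_k0-w_10$ for large $k$. In this proof, *region* means $\mu$-region.

The region of $w_k\mathfrak a$ is independent of $k$. Fix a minimal gallery of regions $D_0,\dots,D_l$ from that of $\mathfrak a$ to that of $w_k\mathfrak a$. Let $\delta_1,\dots,\delta_l\in\Phi_0$ be its root sequence.

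Choose the tame bad sequence so that **$(e,|\Phi_0|,l)$ is lexicographically minimal.** By the minimality of $e$, the first alternative of Lemma 5.2 cannot occur for infinitely many $k$ when the resulting gaps tend to infinity.

**Step 1: prescribing galleries.** Let $E_1,\dots,E_a$ be alcoves in the regions $D_i$, listed in the order of the regions, with repetitions allowed. For $R\gg0$ and then $k\gg0$, a minimal gallery from $\mathfrak a$ to $w_k\mathfrak a$ passes successively through
$$E_1+R\mu,\ E_2+2R\mu,\ \dots,\ E_a+aR\mu .$$
Indeed, this route crosses each $\Phi_0$-wall at most once, and crosses all other walls only in the direction of $\Phi_1$.

Call a sequence *derived from* $(\delta_1,\dots,\delta_l)$ if it is obtained by deleting terms and inserting roots from $\Phi_1$. A gallery from $E$ to $E+R\mu$ contains every root of $\Phi_1$ in its root sequence. Hence, for large $k$, any given derived sequence is a subsequence of the root sequence of a minimal gallery through all the $D_i$. That root sequence is itself derived.

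The same statements hold for galleries from $C$ to $w_kC'$, for any fixed alcoves $C,C'$ and any minimal gallery between the corresponding regions.

Call an $A$-balanced sequence derived from $(\delta_1,\dots,\delta_l)$ a *pattern*. By Theorem 4.6, the largest value of a pattern is $e$.

**Step 2: $A\Phi_0=\Phi_0$.** Let $m_k\to\infty$ slowly enough, and apply Lemma 5.2 with $C=\mathfrak a$ and $C'=\mathfrak a+m_k\mu$. For large $k$, the elements $t^{-m_k\mu}w_kt^{m_k\mu}$ form a tame bad sequence with the same $e$.

They send $0$ to $w_k0+m_k(A\mu-\mu)$. So the set $\Phi_0$ for this new sequence is $\{\gamma\in\Phi_0:\gamma(A\mu)=0\}$. Minimality of $|\Phi_0|$ proves the claim.

**Step 3: moving the base alcove.** By Step 2, $w_k$ permutes the regions, independently of $k$. Extend periodically by $D_{i+l}=w_kD_i$ and $\delta_{i+l}=A\delta_i$. If $l=0$, only $D_0$ is used.

Call an alcove $C$ *admissible* if $(w_k^C)$ is bad and $e(w_k^C)=e$ for large $k$. Suppose that $D_i$ contains an admissible alcove. Minimality of $l$ then shows that $D_i,\dots,D_{i+l}$ is a minimal gallery. By Step 1 and Lemma 5.2, if $E$ is any alcove in one of these regions, then $E+R\mu$ is admissible for $R\gg0$. By induction, both conclusions hold for all $i\ge0$.

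**Step 4: a pattern of value $e$ contains no root of $\Phi_1$.** Suppose that the pattern $(\eta_1,\dots,\eta_f)$ has value $e$ and contains such a root. Extend it and its vectors by $\eta_{j+f}=A\eta_j$ and $\zeta_{j+f}=A\zeta_j$.

The sequence $(\zeta_j)$ is periodic, and $\zeta_j-\zeta_{j-1}$ is a positive multiple of $\eta_j^\vee$. Since some $\eta_j(\mu)$ is positive, some other must be negative. Let $a+f$ be the first index at which this happens. Then $a\ge1$. By Step 2, the root $\eta=\eta_a$ satisfies
$$\eta\in\Phi_1,\qquad A\eta\in-\Phi_1 .$$

For some $i\ge 0$, the sequence
$$(\eta_{a+1},\dots,\eta_{a+f-1})\tag{5.1}$$
is derived from $(\delta_{i+1},\dots,\delta_{i+l})$. It is $As_\eta$-balanced, because $\zeta_{a+f-1}=A\zeta_{a-1}=As_\eta\zeta_a$. The map $s_{\eta_{a+1}}\cdots s_{\eta_{a+f-1}}As_\eta$ is conjugate to $s_{\eta_1}\cdots s_{\eta_f}A$. Hence (5.1) has value $e-1$.

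By Step 3, we can choose adjacent alcoves $E,E'\subset D_i$ such that $E$ is admissible and the step $E\to E'$ has root $\eta$. Let $H$ be the wall between them, and put $x_k=(w_ks_H)^{E'}$. Applying Step 1 and Theorem 4.6 to galleries from $E'$ to $w_kE$ gives
$$e(x_k)\ge e-1\quad\text{for large }k.$$

Since $\eta\in\Phi_1$ and $A\eta\in-\Phi_1$, both $w_kE$ and $w_k^{-1}E$ lie far beyond $H$, on the side of $E'$. In particular, $w_kH\ne H$. The simple reflection $s$ corresponding to $H$ therefore satisfies $\ell(sw_k^Es)=\ell(w_k^E)-2$, and $x_k=sw_k^E$. By (F2),
$$e_b(w_k^E)\ge e_b(x_k)+1\quad\text{for all }b.$$
Thus $e(x_k)=e-1$ and $\operatorname{Top}(x_k)\subset\operatorname{Top}(w_k^E)$. So $(x_k)$ is bad, contradicting the minimality of $e$.

**Step 5: $A\Phi_1=\Phi_1$.** Take a pattern $(\eta_1,\dots,\eta_f)$ of value $e$, with witness $\zeta$. Its terms lie in $\Phi_0$ by Step 4. The map $B=s_{\eta_1}\cdots s_{\eta_f}A$ fixes $\zeta$ and preserves $\Phi_0$. For small $\varepsilon>0$, put
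$$Q=\operatorname{St}(\mu+\varepsilon\zeta),\qquad z=B^{-1}\mu+\varepsilon\zeta .$$
Then $\operatorname{St}(z)=B^{-1}Q$, and $\operatorname{St}(z+t\mu)=Q$ for large $t$. By Lemma 5.3, there are $\theta_1,\dots,\theta_m\in\Phi_1$ such that $\pi_{\theta_m}\cdots\pi_{\theta_1}$ sends the regular vectors of $B^{-1}Q$ into $Q$. We may assume $m\ge1$.

Apply Lemma 4.1 to $(\theta_1,\dots,\theta_m,\eta_1,\dots,\eta_f)$. Let $E$ consist of the first $m$ indices and $J$ of the others. Take $Q_0=B^{-1}Q$, $Q_j=V$ for $0<j<m$, and $Q_j=Q$ for $j\ge m$.

We obtain a pattern $J'\supset J$ of value at least $e$. By Step 4, $J'=J$. Its witness is therefore not moved by any $\pi_{\theta_j}$, and so lies in $B^{-1}Q\cap Q$. This vector is positive on both $\Phi_1$ and $B^{-1}\Phi_1=A^{-1}\Phi_1$. Each of these sets is half of $\Phi\setminus\Phi_0$, so they coincide.

**Step 6: conclusion.** For large $k$, take a minimal gallery from $\mathfrak a$ to $w_k\mathfrak a$ through all of $D_0,\dots,D_l$. Choose $J$ as in Theorem 4.6, so that $[y_J]\in\operatorname{Top}(w_k)$.

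By Step 4, all folds are in $\Phi_0$-walls. The folded gallery thus has $\ell(w_k)-l$ steps with root in $\Phi_1$ and none with root in $-\Phi_1$. By Step 5, $\bar y_J$ preserves $\Phi_1$. Now (2.1) gives
$$\langle2\rho,\nu_{[y_J]}\rangle\ge\sum_{\gamma\in\Phi_1}\gamma(v_{y_J})=\ell(w_k)-l .$$
So $\operatorname{gap}(w_k)\le l$ for all large $k$, a contradiction. ∎

## 6. Proofs of Theorem A and Corollary C

Below, $O(1)$ denotes a quantity bounded in terms of $\Phi$ alone.

*Proof of Theorem A.* We may assume $\kappa(b)=\kappa(w)$, since otherwise both varieties are empty. We have $\lambda=w(0)^+$ and $\ell(w)=\langle2\rho,\lambda^\diamond\rangle+O(1)$.

Suppose first that $X_w(b_0)\ne\emptyset$. By Theorem 5.1, there is $b_1\in\operatorname{Top}(w)$ with $\langle2\rho,\lambda^\diamond-\nu_{b_1}\rangle\le O(1)$. By Mazur's inequality, $\lambda^\diamond-\nu_{b_1}$ is a nonnegative combination of simple coroots. Hence it is at most $c\rho^\vee$ for $c$ large, and so $b_0\le b\le b_1$. By Corollary 3.2, both $b$ and $b_0$ are top classes. This gives nonemptiness and (1.1).

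Suppose conversely that $X_w(b)\ne\emptyset$. Let $\nu\le\nu_b$ be the Newton point of $b_{\min}(w)$, and let $v\in W\nu$ satisfy (3.1). The last condition in (3.1) implies $\gamma(w0)\ge-1$ whenever $\gamma(v)>0$.

Choose a closed Weyl chamber containing $v+\varepsilon w(0)$ for all small $\varepsilon>0$, and let $\rho'$ be the conjugate of $\rho^\vee$ in it. Both $v$ and $w(0)+\rho'$ lie in this chamber. Since $z\mapsto z^+$ is distance non-increasing,
$$\langle\lambda^\diamond,\nu\rangle=\langle\lambda,\nu\rangle\le\langle w(0)+\rho',v\rangle+|\rho^\vee||\nu|\le|\nu|^2+2|\rho^\vee||\nu| .$$
On the other hand, the hypothesis gives $\langle\lambda^\diamond,\nu\rangle\ge|\nu|^2+c\langle\rho^\vee,\nu\rangle$. On the dominant cone, $\langle\rho^\vee,\nu\rangle$ is at least a fixed positive multiple of $|\nu|$. For $c$ large this forces $\nu=0$, so $X_w(b_0)\ne\emptyset$.

Finally, let $G_{\rm ad}$ be $F$-simple. The inverse of an irreducible Cartan matrix has positive entries. So every simple coroot coefficient of $\lambda^\diamond$ is at least a fixed positive multiple of $\langle2\rho,\lambda\rangle$. The hypothesis therefore holds once $\ell(w)$ exceeds a constant times $1+\langle2\rho,\nu_b\rangle$. ∎

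*Proof of Corollary C.* Let $\mathcal A$ be the set of $w\in\operatorname{Adm}(\mu)$ that have minimal length in $W_Kw$. The decomposition into fine affine Deligne–Lusztig varieties ([GH]; see also [Sa24]) gives
$$\dim X(\mu,b)_K=\max_{w\in\mathcal A}\dim X_w(b).\tag{6.1}$$

The closure of $It^\mu I$ contains a basic point. Its generic class $b_1$ satisfies $h(b_1)-h(b_0)\le\langle\rho,\mu\rangle+O(1)$. By (F5) and (F6), its basic locus has codimension at most $\langle\rho,\mu\rangle+O(1)$. By (F4), $\dim X(\mu,b_0)_I\ge\langle\rho,\mu\rangle-O(1)$. The same bound holds at level $K$, since the projection has fibres of bounded dimension.

By (6.1) and (4.3), there is therefore $w_1\in\mathcal A$ with $X_{w_1}(b_0)\ne\emptyset$ and $\ell(w_1)\ge\langle2\rho,\mu\rangle-O(1)$.

Call $w\in\mathcal A$ *long* if $\ell(w)\ge\ell(w_1)-|W|-\dim V$. If $w\in Wt^\lambda W$ is long, then $\lambda\le\mu$ and $\mu-\lambda$ is bounded. For $c'$ large, Theorem A gives $e_b(w)=e_{b_0}(w)$ for all long $w$.

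By (4.3), an element that is not long has $\ell(w)+e(w)<\ell(w_1)+e(w_1)$. It cannot attain the maximum in (6.1) for either $b$ or $b_0$. The corollary follows. ∎
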